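# The Matrix–Vector Complexity of Spike Detection with Non-Gaussian Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many matrix–vector products are needed to detect and to estimate a spike in a large sample covariance matrix with iid noise that need not be Gaussian. The lower bounds hold for all adaptive randomized algorithms, with unrestricted computation. Above the Baik–Ben Arous–Péché (BBP) threshold, the Lanczos iteration uses the optimal number of products, including the leading constant. No algorithm with sublinearly many products estimates the spike better than principal component analysis. Below the threshold, no such algorithm detects the spike better than a coin toss. This holds even though non-Gaussian noise makes weaker spikes detectable in polynomial time. The proofs combine a van Trees inequality built from a Stein kernel with a convexity argument for the posterior distribution.

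## 1. Introduction

Abi Younes, Ding and Trogdon [1] asked for a consistent estimator of the number of spikes of an $N\times N$ covariance matrix that uses far fewer than $N$ matrix–vector products. They showed that $\mathrm O(\log N)$ Lanczos steps suffice, for general entry distributions, when all spikes exceed the BBP threshold [3]. Two questions remain. Can another algorithm use fewer products? Can a sublinear algorithm find weaker spikes?

For Gaussian data the second answer is negative for statistical reasons, since subcritical spikes cannot be detected consistently at all [20]. For non-Gaussian data this obstruction disappears. Applying a suitable function to each entry lowers the threshold by a factor equal to the Fisher information of the noise, and it improves the estimate of the spike [15, 18, 21]. The factor can be arbitrarily large. An adaptive algorithm may read selected rows and columns, transform them, and feed the results back into the matrix, so it might capture part of this gain.

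We prove that it cannot. For matrix–vector algorithms, the BBP threshold is a universal computational threshold, and above it the Lanczos iteration is optimal.

### 1.1. The model and the two problems

Let $c_N=N/M\to c\in(0,\infty)$. Let $X$ be an $N\times M$ real matrix with iid entries of mean zero, variance one and density $p$. Fix $d>0$, and let $\mathbf u\sim\mathcal N(0,I_N)$ and $\mathbf g\sim\mathcal N(0,I_M)$ be independent of each other and of $X$. The null and spiked models are

$$
\mathbb P_0:\ Y=X,\qquad\qquad \mathbb P:\ Y=X+H,\quad H=\sqrt{d/N}\,\mathbf u\mathbf g^*. \tag{1.1}
$$

The sample covariance matrix is $W=YY^*/M$. Under $\mathbb P$ and given $\mathbf u$, the columns of $Y$ are iid with covariance $\Sigma=I+d\,\mathbf u\mathbf u^*/N$. Set

$$
\theta=\frac d{\sqrt c},\qquad \rho(d)=\frac{(1-c/d^2)_+}{1+c/d},\qquad n_*=\frac{\log N}{\log\theta}\quad(\text{for }\theta>1).
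$$

The BBP threshold is $\theta=1$, and $\rho(d)$ is the limiting squared overlap of principal component analysis (PCA).

**Assumption 1.** One of the following holds.

- **(G)** $X_{11}$ is the sum of an arbitrary random variable and an independent Gaussian of variance $\sigma^2>0$.
- **(S)** The density $p$ is smooth and positive, and $p^{(j)}/p$ is bounded for each $j$.

The constant $\sigma$ may be arbitrarily small. Case (S) includes the Student and logistic laws. Some regularity is necessary, because with $\pm1$ noise a single column distinguishes the two models. The Fisher information $\mathcal I=\int (p')^2/p$ is finite in both cases, and $\mathcal I>1$ unless the noise is Gaussian.

An *algorithm with $n$ products* requests, at each of $n$ steps, either $Y\mathbf w$ or $Y^*\mathbf v$. The side and the vector are arbitrary measurable functions of the earlier answers and an independent random seed. The seed and the answers form the *transcript*. The algorithm may know $d$ and $p$. A product with $W$ counts as two products.

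**Detection.** Let $\mathrm{TV}(n)$ be the supremum, over such algorithms, of the total variation distance between the laws of the transcript under $\mathbb P_0$ and $\mathbb P$. A consistent test exists exactly when $\mathrm{TV}(n)\to1$.

**Estimation.** Let $\mathcal O(n)$ be the supremum of $\mathbb E\big[(\widehat{\mathbf u}^*\mathbf u)^2/\|\mathbf u\|^2\big]$ over such algorithms that output a unit vector $\widehat{\mathbf u}$.

We call $n=n(N)$ *sublinear* if $n=o(N)$ in case (G), or if $n\le N^{1-\delta}$ for some $\delta>0$ in case (S). The latter is the meaning of $n\ll N$ in [1].

### 1.2. An overview of the results and the method

The following statement collects Theorems 6.1 and 6.2 and Corollary 6.3.

**Theorem (Informal).** *Suppose that Assumption 1 holds and $\mathbb EX_{11}^4<\infty$.*

1. *If $\theta>1$, detection takes $(\frac12+o(1))n_*$ products and estimation takes $(1+o(1))n_*$ products. The Lanczos iteration attains both counts.*
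2. *No algorithm with sublinearly many products exceeds the PCA overlap $\rho(d)$.*
3. *If $\theta<1$, no such algorithm detects the spike. In case (G), $\mathrm{TV}(n)\le K\sqrt{n/N}$, and both problems have complexity of exact order $N$ throughout $1/\mathcal I<\theta<1$.*

The main difficulty is that conditioning on adaptive products restricts a product measure to a random affine subspace. For non-Gaussian noise, the resulting law has no useful closed form. We proceed in three steps.

First, we bound the information about $\mathbf u$ by moving $\mathbf u$ and hiding the change in the noise. Translating the noise would cost the Fisher information $\mathcal I$. We instead move each entry at a speed given by its Stein kernel, which costs only the inverse variance. The two motions differ by a centered random term that a few products can hardly see. This gives a sharp recursion for the overlaps.

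Second, when $\theta<1$, we apply the same inequality under a tilted measure. This shows that a macroscopic overlap is exponentially unlikely.

Third, after the last query, we reveal all of the noise except a small Gaussian part. The posterior then has an explicit and nearly quadratic potential. A direction of small curvature would contradict the second step. Hence the posterior covariance is bounded, and a second moment argument rules out detection.

### 1.3. Review and discussion of earlier work

Earlier lower bounds restrict either the noise or the algorithm.

- **Arbitrary algorithms, invariant noise.** The closest work is that of Simchowitz, El Alaoui and Recht [22], who proved logarithmic lower bounds for PCA using spiked GOE matrices. Later bounds use Wishart matrices [8, 24], or reduce adaptive algorithms to block Krylov methods on randomly rotated matrices [4, 11, 12]. These arguments depend on rotational invariance, and so cannot address the gain from non-Gaussian noise.
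- **Restricted algorithms.** Celentano, Montanari and Wu [10] and Montanari and Wu [19] proved that approximate message passing is optimal among first-order methods with a fixed number of Lipschitz iterations. The second paper allows non-Gaussian noise for coordinatewise iterations. Our recursion (4.4) is the familiar Gaussian state evolution, now as an upper bound for all algorithms. Y. Zhang [25] found the sharp degree threshold for estimators of the form $q(A)\mathbf b$, with $q$ a polynomial and $A$ a spiked GOE matrix.

Our tools also have precedents. We use the van Trees inequality [14], Stein kernels [9, 17], and the reverse heat flow of [13]. Bounding the Fisher information of a marginal by a trial vector field is an idea of Ball, Barthe and Naor [5].

We treat white noise in the additive form (1.1). For Gaussian noise this agrees with the form $\Sigma^{1/2}X$ used in [1]. We do not treat that form for non-Gaussian $X$, a general unknown bulk covariance, or detection at exactly $\theta=1$.

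### 1.4. Organization and conventions

Section 2 gives the upper bounds. Section 3 decomposes the noise and computes the likelihood of a transcript. Section 4 contains the first two steps above, and Section 5 contains the third. The main theorems are proved in Section 6.

For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_F$ and $\langle\cdot,\cdot\rangle$ are the Frobenius norm and inner product, and $\circ$ is the entrywise product. We write $P^\perp=I-P$. The sum of the $k$ largest squared coordinates of $\mathbf b$ is denoted by $\|\mathbf b\|_{(k)}^2$; it is a convex function of $\mathbf b$. The letter $K$ denotes constants independent of $N$, $n$ and the algorithm.

## 2. The Lanczos iteration and the upper bounds

Put $\gamma_\pm=(1\pm\sqrt c)^2$, and let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $W$. We use two known facts, valid for any standardized entry law with a finite fourth moment.

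**Lemma 2.1.**

(a) ([2]) *There is a sequence $\epsilon_N\to0$ such that, with probability tending to one, the $\min(N,M)$ largest eigenvalues of $XX^*/M$ lie in $E_N=[\gamma_--\epsilon_N,\gamma_++\epsilon_N]$.*

(b) ([6, Sections 2.3 and 3.1]) *Let $\theta>1$. Under $\mathbb P$, in probability, $\lambda_1\to\gamma_1=(1+d)(1+c/d)>\gamma_+$, and the corresponding unit eigenvector $\mathbf u_1$ satisfies $(\mathbf u_1^*\mathbf u)^2/\|\mathbf u\|^2\to\rho(d)$.*

### 2.1. Detection and estimation by Lanczos

Let $\widehat T_m$ be the Chebyshev polynomial of degree $m$, transplanted from $[-1,1]$ to $E_N$. Since $\gamma_1=1+c+\sqrt c(\theta+\theta^{-1})$, under $\mathbb P$ we have

$$
\widehat T_m(\lambda_1)=(\theta+o_{\mathbb P}(1))^m\qquad(m\to\infty). \tag{2.1}
$$

Set $\varphi(x)=x\widehat T_{m-1}(x)$, $F=\varphi^2\mathbf 1_{E_N}$ and $\mu_N=N^{-1}\mathbb E_0\operatorname{tr}F(W)$. None of these depends on $d$.

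**Algorithm 1.** *Input:* a budget of $n$ products.

1. Run $m=\lfloor n/2\rfloor$ Lanczos steps on $W$ from a uniformly distributed unit vector $\mathbf q$.
2. Declare a spike if $\|\varphi(W)\mathbf q\|^2>\mu_N+m^2N^{-1/2}$.
3. Return the top Ritz vector as $\widehat{\mathbf u}$.

**Proposition 2.2.** *Let $\theta>1$, $\delta>0$ and $\mathbb EX_{11}^4<\infty$. For $n=\lceil(\frac12+\delta)n_*\rceil$, the test is consistent. For $n=\lceil(1+\delta)n_*\rceil$, the squared overlap of $\widehat{\mathbf u}$ tends to $\rho(d)$ in probability.*

*Proof.* The function $F$ is bounded and has total variation at most $Km$. Replacing one column of $X$, or adding $H$, changes $W$ by rank at most two. By interlacing, this changes $\operatorname{tr}F(W)$ by at most $Km$. The Efron–Stein inequality therefore gives $N^{-1}\operatorname{tr}F(W)=\mu_N+\mathrm O_{\mathbb P}(mN^{-1/2})$ under both models. The same holds for $\mathbf q^*F(W)\mathbf q$, whose variance given $W$ is $\mathrm O(1/N)$.

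Under $\mathbb P_0$, Lemma 2.1(a) gives $\|\varphi(W)\mathbf q\|^2=\mathbf q^*F(W)\mathbf q$ with probability tending to one. Under $\mathbb P$, the left side is larger by at least $\varphi(\lambda_1)^2(\mathbf u_1^*\mathbf q)^2$. By (2.1), this is $N^{-1/2+\delta+o_{\mathbb P}(1)}$. The test is thus consistent.

For estimation we use the standard Chebyshev argument, as in [16]. By interlacing of singular values, with probability tending to one all eigenvalues of $W$ lie in $E_N$, except for $\lambda_1$ and possibly $0$ and $\lambda_{\min(N,M)}$. The polynomial $x(x-\lambda_{\min(N,M)})\widehat T_{m-3}(x)$ has degree $m-1$. It equals $N^{(1+\delta)/2+o_{\mathbb P}(1)}$ at $\lambda_1$ and is bounded at the other eigenvalues. Hence the Krylov space contains a vector asymptotically parallel to $\mathbf u_1$. The top Ritz value then tends to $\gamma_1$, and the spectral gap forces $|\widehat{\mathbf u}^*\mathbf u_1|\to1$. Apply Lemma 2.1(b). ∎

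### 2.2. Reading the whole matrix

The next result is due to Jung, Chung and Lee [15], under different regularity conditions. We include the short argument for our setting.

**Proposition 2.3.** *If Assumption 1 holds and $\theta\mathcal I>1$, then $\mathrm{TV}(N)\to1$ and $\liminf\mathcal O(N)\ge\rho(d\mathcal I)$.*

*Proof.* With $N$ products we can read $Y$. Approximate $-p'/p$ in $L^2(p)$ by a function in $C_c^\infty$, and standardize it to obtain $\psi$ with $\mathbb E\psi(X_{11})=0$ and $\mathbb E\psi(X_{11})^2=1$. Then $\beta=\mathbb E\psi'(X_{11})$ has $\beta^2$ arbitrarily close to $\mathcal I$. Entrywise,

$$
\psi(Y)=\psi(X)+\beta H+(\psi'(X)-\beta)\circ H+\mathrm O(H\circ H).
$$

The third term has norm at most $\sqrt{d/N}\,\|\mathbf u\|_\infty\|\mathbf g\|_\infty\|\psi'(X)-\beta\|=\mathrm O_{\mathbb P}(\log N)$. The fourth has Frobenius norm $\mathrm O_{\mathbb P}(1)$. Both are $o_{\mathbb P}(\sqrt N)$. The claims follow from Lemma 2.1, applied to $\psi(X)$ with spike strength $\beta^2d$. ∎

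## 3. Noise decomposition and adaptive likelihoods

### 3.1. A Gaussian part and an approximate Stein kernel

Fix $\epsilon\in(0,1)$.

**Lemma 3.1.** *In case (G), there is a constant $s\in(0,1)$ with the following properties.*

1. *$X=X'+sZ$, where $Z$ is a standard Gaussian matrix, and $X'$ is independent of $Z$ with iid entries of smooth positive density $e^{-U}$.*
2. *There is $\tau\in C_c^\infty(\mathbb R)$ such that, with $\chi=U''\tau^2+(\tau')^2$,*

$$
\mathbb E\tau(X'_{11})=1,\qquad \mathbb E\chi(X'_{11})\le1+\epsilon,\qquad \|\tau\|_\infty+\|\chi\|_\infty\le K.
$$

*In case (S), for any fixed $\varpi>0$ and large $N$, the same holds with $s=N^{-\varpi}$, after changing the law of $X$ by $o(1)$ in total variation.*

*Proof.* See Appendix B. ∎

The change of law affects $\mathrm{TV}(n)$ and $\mathcal O(n)$ by $o(1)$, so we assume this decomposition in all lower bounds.

From now on, $C$ denotes a quantity bounded by $Ks^{-K_0}$, where $K_0$ is an absolute constant and $K$ may depend on $\epsilon$. In case (G), $C$ is a constant. In case (S), we choose $\varpi$ last, so that each $C$ is below any prescribed small power of $N$. An event is *exponentially unlikely* if its probability is at most $e^{-N/C}$.

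Let $B_{lj}=\tau(X'_{lj})-1$. Let $\Omega$ be the event that $\|B\|\le K\sqrt N$ and that every row and column average of $\chi(X')$ is at most $1+2\epsilon$. The entries of $B$ are iid, bounded and centered. By [23, Theorem 4.4.5] and Hoeffding's inequality, $\Omega^c$ is exponentially unlikely.

### 3.2. The likelihood of a transcript

By conditioning on the seed, it suffices to prove bounds that are uniform over deterministic algorithms. Set

$$
k=n+1,\qquad \Delta=k\log(eN/k).
$$

Through Section 5 we assume that $N$ is large, that $k\le\min(N,M)/2$, and that $\Delta\le N/C$ for a sufficiently large $C$.

We may take the queries on each side to be orthonormal. Let $\mathcal F_t$ be generated by the first $t$ answers. Let $P_t$ and $Q_t$ project onto the spans of the vectors in $\mathbb R^N$ and $\mathbb R^M$, respectively, queried in the first $t$ steps. Define an orthogonal projection on matrices by

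$$
\Pi_tA=A-P_t^\perp AQ_t^\perp=P_tA+P_t^\perp AQ_t .
$$

All three projections are $\mathcal F_{t-1}$-measurable. Given the past, the answer at step $t$ is equivalent to $(\Pi_t-\Pi_{t-1})Y$.

**Lemma 3.2.** *If $Y=A+sZ$ with $A$ deterministic, the transcript up to time $t$ has density*

$$
\exp\big(-\|\Pi_t(Y-A)\|_F^2/(2s^2)\big)
$$

*with respect to a $\sigma$-finite measure that does not depend on $A$.*

*Proof.* This is the usual Gaussian conditioning, as in [22]. By induction, given $\mathcal F_{t-1}$, the matrix $(I-\Pi_{t-1})Z$ is standard Gaussian on the range of $I-\Pi_{t-1}$. The new answer is therefore Gaussian on the range of $\Pi_t-\Pi_{t-1}$, with mean $(\Pi_t-\Pi_{t-1})A$ and covariance $s^2I$. Multiply these conditional densities and use the orthogonality of the ranges. ∎

## 4. Analysis of adaptive algorithms

### 4.1. A van Trees inequality

**Proposition 4.1.** *Let $t\le n$, and let $P\succeq P_t$ be an $\mathcal F_t$-measurable orthogonal projection of rank at most $k$. Put $\mathcal K=\sigma(\mathcal F_t,P\mathbf u,\mathbf g)$. Let $\Psi\ge0$ be bounded and $\mathcal K$-measurable with $\mathbb E\Psi=1$, and write $\widetilde{\mathbb E}=\mathbb E[\Psi\,\cdot\,]$. Let $\mathbf a,\mathbf b$ be square integrable $\mathcal K$-measurable vectors with $Q_t\mathbf b=Q_t\mathbf g$. Then*

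$$
\widetilde{\mathbb E}\|\mathbf u-\mathbf a\|^2\ge\frac{N^2}{N+R}-2k, \tag{4.1}
$$

*where*

$$
R=(1+3\epsilon)\,d\,\widetilde{\mathbb E}\|\mathbf b\|^2+C\,\widetilde{\mathbb E}\|\mathbf b\|_{(k)}^2+C\,\widetilde{\mathbb E}\big[\|\mathbf b\|^2\mathbf 1_{\Omega^c}\big].
$$

*By transposition, the same holds with the roles of $\mathbf u$ and $\mathbf g$ exchanged and $(N,d)$ replaced by $(M,d/c_N)$.*

The leading coefficient of $R$ does not involve $s$ or $\mathcal I$. This is the source of universality.

*Proof.* **Step 1: the vector fields.** Put $\mathbf u'=P^\perp\mathbf u$. By Lemma 3.2, the conditional density of $(X',\mathbf u')$ given $\mathcal K$ is proportional to $e^{-\mathcal U}$, where

$$
\mathcal U=\sum_{l,j}U(X'_{lj})+\frac12\|\mathbf u'\|^2+\frac1{2s^2}\big\|\Pi_tY-\Pi_t(X'+H)\big\|_F^2 .
$$

Under this conditioning $\Pi_t$, $\Pi_tY$, $\mathbf a$ and $\mathbf b$ are fixed, and $H$ is affine in $\mathbf u'$. In particular, we never differentiate the algorithm.

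For $1\le i\le N$, put $\mathbf v_i=P^\perp\mathbf e_i$ and $G_i=\mathbf v_i\mathbf b^*$. Define a vector field on the space of pairs $(X',\mathbf u')$ by

$$
\xi_i=\big(-\sqrt{d/N}\;\tau(X')\circ G_i,\ \ \mathbf v_i\big).
$$

Since $P_t\mathbf v_i=0$ and $Q_t\mathbf b=Q_t\mathbf g$, we have $\Pi_t(\mathbf v_i\mathbf g^*)=\Pi_tG_i$. The derivative of $\Pi_t(X'+H)$ along $\xi_i$ is thus $-\sqrt{d/N}\,\Pi_t(B\circ G_i)$.

Let $S_i=\xi_i\cdot\nabla\mathcal U-\operatorname{div}\xi_i$. The integration by parts identities (A.1) give

$$
\sum_i\mathbb E[(u_i-a_i)S_i\mid\mathcal K]=\operatorname{tr}P^\perp\ge N-k,\qquad \sum_i\mathbb E[S_i^2\mid\mathcal K]=\mathbb E[J\mid\mathcal K]. \tag{4.2}
$$

Here, because $\sum_i(G_i)_{lj}^2=P^\perp_{ll}b_j^2$,

$$
J=\operatorname{tr}P^\perp+\frac dN\sum_{l,j}\chi(X'_{lj})P^\perp_{ll}b_j^2+\frac d{Ns^2}\sum_i\|\Pi_t(B\circ G_i)\|_F^2 .
$$

There are no boundary terms, since $\tau$ has compact support and the density has Gaussian decay in $\mathbf u'$. Every integrand is bounded by a polynomial in $\mathbf u'$ and $\Pi_t(Y-X'-H)$, and so is integrable.

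**Step 2: a bound on $J$ for all possible queries.** On $\Omega$, each column $j$ satisfies

$$
\sum_l\chi(X'_{lj})P^\perp_{ll}\le(1+2\epsilon)N+Kk .
$$

For the last term of $J$, use $\|\Pi_tA\|_F^2\le\|P_tA\|_F^2+\|AQ_t\|_F^2$. Let $D_j$ be the diagonal matrix formed from column $j$ of $B$. Then

$$
\sum_i\|P_t(B\circ G_i)\|_F^2=\sum_jb_j^2\,\|P_tD_jP^\perp\|_F^2\le Kk\|\mathbf b\|^2 .
$$

Moreover, $B\circ G_i=\operatorname{diag}(\mathbf v_i)B\operatorname{diag}(\mathbf b)$ and $\sum_i\operatorname{diag}(\mathbf v_i)^2\preceq I$. Hence

$$
\sum_i\|(B\circ G_i)Q_t\|_F^2\le\|B\operatorname{diag}(\mathbf b)Q_t\|_F^2\le\|B\|^2\sum_j(Q_t)_{jj}b_j^2\le\|B\|^2\|\mathbf b\|_{(k)}^2 .
$$

The last step holds because the numbers $(Q_t)_{jj}$ lie in $[0,1]$ and sum to at most $k$. On $\Omega$ we conclude that

$$
J\le N+d\,(1+2\epsilon+Ck/N)\|\mathbf b\|^2+C\|\mathbf b\|_{(k)}^2 ,
$$

and $Ck/N\le\epsilon$. Off $\Omega$, boundedness of $\tau$ and $\chi$ gives $J\le N+C\|\mathbf b\|^2$. Thus $\widetilde{\mathbb E}J\le N+R$.

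By (4.2) and Cauchy–Schwarz, $(N-k)^2\le(N+R)\,\widetilde{\mathbb E}\|\mathbf u-\mathbf a\|^2$. This implies (4.1). ∎

We will take $\mathbf b=\mathbb E[\mathbf g\mid\mathcal H]$ for a $\sigma$-field $\mathcal H\subset\mathcal K$ with respect to which $\Psi$ is measurable. Summing over subsets of size $k$ gives $\mathbb Ee^{\|\mathbf g\|_{(k)}^2/4}\le\binom Mk2^{k/2}$. Jensen's inequality, the entropy inequality (A.2) and Cauchy–Schwarz then yield

$$
\widetilde{\mathbb E}\|\mathbf b\|_{(k)}^2\le4\,\widetilde{\mathbb E}\log\Psi+K\Delta,\qquad
\widetilde{\mathbb E}\big[\|\mathbf b\|^2\mathbf 1_{\Omega^c}\big]\le KN\|\Psi\|_\infty\,\mathbb P(\Omega^c)^{1/2}. \tag{4.3}
$$

### 4.2. The overlap recursion

Append a query at step $k$ so that the range of $P_k$ contains the output $\widehat{\mathbf u}$. For a test, append any query. Let $\mathcal H_0$ be trivial, and let $\mathcal H_t=\sigma(\mathcal F_{t-1},P_t\mathbf u,Q_t\mathbf g)$ for $1\le t\le k$. Define

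$$
\mathbf a_t=\mathbb E[\mathbf u\mid\mathcal H_t],\quad \mathbf b_t=\mathbb E[\mathbf g\mid\mathcal H_t],\quad x_t=\frac{\mathbb E\|\mathbf a_t\|^2}N,\quad y_t=\frac{\mathbb E\|\mathbf b_t\|^2}M .
$$

We have $P_t\mathbf a_t=P_t\mathbf u$ and $Q_t\mathbf b_t=Q_t\mathbf g$. Therefore $\mathbb E\|P_t\mathbf u\|^2\le Nx_t$ and $\mathbb E\|Q_t\mathbf g\|^2\le My_t$.

Write $f(x)=x/(1+x)$, $d'=(1+4\epsilon)d$ and $\theta'=d'/\sqrt c$.

**Corollary 4.2.** *We have $x_0=y_0=0$ and, for $0\le t\le n$,*

$$
x_{t+1}\le f(d'y_t/c)+C\Delta/N,\qquad y_{t+1}\le f(d'x_t)+C\Delta/N. \tag{4.4}
$$

*If $\theta>1$, then for $t\le k$,*

$$
\mathbb E\|P_t\mathbf u\|^2+\mathbb E\|Q_t\mathbf g\|^2\le C(\theta')^t\Delta . \tag{4.5}
$$

*Proof.* Apply Proposition 4.1 and (4.3) with $P=P_{t+1}$, $\mathbf a=\mathbf a_{t+1}$, $\mathbf b=\mathbf b_t$ and $\Psi=1$. Since $\mathbb E\|\mathbf u-\mathbf a_{t+1}\|^2=N(1-x_{t+1})$, we obtain

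$$
x_{t+1}\le f(R/N)+2k/N,\qquad R/N\le d'y_t/c+C\Delta/N.
$$

The function $f$ is increasing and $1$-Lipschitz on $[0,\infty)$, which gives the first inequality. The second is its transpose. Finally, $f(x)\le x$, so $m_t=\max(x_t,y_t/\sqrt c)$ satisfies $m_{t+1}\le\theta'm_t+C\Delta/N$. This proves (4.5). ∎

### 4.3. Exponential moments below the threshold

In the rest of Sections 4 and 5, write $P=P_n$, $Q=Q_n$, $\Pi=\Pi_n$ and

$$
\mathbf z=(\mathbf z_1,\mathbf z_2)=(P\mathbf u,Q\mathbf g).
$$

Given the transcript, $\mathbf z$ lies in a space of dimension $n$.

**Lemma 4.3.** *If $\theta'<1$, there is $\kappa\ge1/C$ such that*

$$
\mathbb E\exp\big(\kappa\min(\|\mathbf z\|^2,N)\big)\le e^{C\Delta}.
$$

*Proof.* Let $\kappa\in(0,1)$ be small, to be fixed at the end. The quantities $C$ in this proof do not depend on it. Denote the expectation in the statement by $\mathcal Z\ge1$, and set

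$$
\Psi=\mathcal Z^{-1}\exp\big(\kappa\min(\|\mathbf z\|^2,N)\big),\qquad \ell=\widetilde{\mathbb E}\|\mathbf z\|^2 .
$$

Then $\Psi\le e^{\kappa N}$ and

$$
0\le\widetilde{\mathbb E}\log\Psi\le\kappa\ell-\log\mathcal Z\le\kappa\ell . \tag{4.6}
$$

It therefore suffices to prove $\ell\le C\Delta$.

We first show that the tilt barely increases $\|\mathbf u\|^2$. Given $(\mathcal F_n,X',\mathbf g)$, the density of $\mathbf u$ is proportional to

$$
\exp\big(-\|\mathbf u\|^2/2-\|\Pi(Y-X'-H)\|_F^2/(2s^2)\big).
$$

Integrate by parts along the radial field $\mathbf u$. With $S=\langle Z,\Pi H\rangle/s$, this gives

$$
\widetilde{\mathbb E}\|\mathbf u\|^2-N=\widetilde{\mathbb E}S+\mathbb E[\mathbf u\cdot\nabla_{\mathbf u}\Psi]\le\widetilde{\mathbb E}S+2\kappa\ell .
$$

By Lemma 3.2, given $(X',\mathbf u,\mathbf g)$, the variable $\exp\big(\sqrt\kappa S-\kappa\|\Pi H\|_F^2/(2s^2)\big)$ is the likelihood ratio of the signal $(1+\sqrt\kappa)H$ to the signal $H$. It has mean one, so (A.2) and (4.6) give

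$$
\widetilde{\mathbb E}S\le\sqrt\kappa\,\ell+\frac{\sqrt\kappa}{2s^2}\,\widetilde{\mathbb E}\|\Pi H\|_F^2 .
$$

Now $\|\Pi H\|_F^2\le(d/N)\|\mathbf z\|^2(\|\mathbf u\|^2+\|\mathbf g\|^2)$. The event $\|\mathbf u\|^2+\|\mathbf g\|^2>2(N+M)$ is exponentially unlikely. For small $\kappa$, Cauchy–Schwarz and $\Psi\le e^{\kappa N}$ show that it contributes at most $1$. Hence $\widetilde{\mathbb E}\|\Pi H\|_F^2\le K\ell+1$, and

$$
\widetilde{\mathbb E}\|\mathbf u\|^2-N\le C\sqrt\kappa\,\ell+C. \tag{4.7}
$$

Let $\mathbf a$ and $\mathbf b$ be the conditional means of $\mathbf u$ and $\mathbf g$ given $\mathcal H=\sigma(\mathcal F_n,\mathbf z)$. As $\Psi$ is $\mathcal H$-measurable, $\widetilde{\mathbb E}\|\mathbf u-\mathbf a\|^2=\widetilde{\mathbb E}\|\mathbf u\|^2-\widetilde{\mathbb E}\|\mathbf a\|^2$. Combine (4.1), (4.3), (4.6), (4.7) and $N^2/(N+R)\ge N-R$. For small $\kappa$, this gives the first of the following inequalities, and transposition gives the second:

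$$
\widetilde{\mathbb E}\|\mathbf a\|^2\le d'\,\widetilde{\mathbb E}\|\mathbf b\|^2+C\sqrt\kappa\,\ell+C\Delta,\qquad
\widetilde{\mathbb E}\|\mathbf b\|^2\le\frac{d'}c\,\widetilde{\mathbb E}\|\mathbf a\|^2+C\sqrt\kappa\,\ell+C\Delta .
$$

Since $(d')^2/c<1$, it follows that

$$
\ell\le\widetilde{\mathbb E}\|\mathbf a\|^2+\widetilde{\mathbb E}\|\mathbf b\|^2\le C\sqrt\kappa\,\ell+C\Delta .
$$

Choosing $\kappa$ so that also $C\sqrt\kappa\le1/2$ proves the lemma. ∎

## 5. The posterior distribution of the spike

Once the queries are over, we reveal $X'$. This can only increase the total variation distance. Let $\mathcal G=\sigma(\mathcal F_n,X')$. By Lemma 3.2, the likelihood ratio on $\mathcal G$ of a fixed signal $A$ to the null model is

$$
L(A)=\exp\big(s^{-2}\langle\Pi(Y-X'),A\rangle-\tfrac12s^{-2}\|\Pi A\|_F^2\big).
$$

The likelihood ratio of $\mathbb P$ to $\mathbb P_0$ on $\mathcal G$ is the prior average $\bar L$ of $L(H)$. Let $\mathbb E_{\mathcal G}$ denote expectation under the posterior, which has density $L(H)/\bar L$ with respect to the prior. Put

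$$
\Theta=s^{-2}\|\Pi\,\mathbb E_{\mathcal G}H\|_F^2,\qquad \Gamma=\mathbb E_{\mathcal G}[\mathbf z\mathbf z^*].
$$

### 5.1. A second moment bound

**Lemma 5.1.** *For every $\omega>0$, the total variation distance between $\mathbb P_0$ and $\mathbb P$ on $\mathcal G$ is at most $\big(e^\omega-1+2\,\mathbb P(\Theta>\omega)\big)^{1/2}$.*

*Proof.* For two signals $H_1,H_2$,

$$
L(H_1+H_2)=L(H_1)L(H_2)\exp\big(-s^{-2}\langle\Pi H_1,\Pi H_2\rangle\big).
$$

The left side has $\mathbb P_0$-mean one. Average over independent $H_1,H_2$ from the prior, and apply Jensen's inequality under the product of two posteriors. This gives $\mathbb E_0[\bar L^2e^{-\Theta}]\le1$. Hence $L_\omega=\bar L\,\mathbf 1_{\{\Theta\le\omega\}}$ satisfies

$$
\mathbb E_0(1-L_\omega)^2\le1-2\,\mathbb P(\Theta\le\omega)+e^\omega .
$$

The total variation distance is $\mathbb E_0(1-\bar L)_+\le\mathbb E_0|1-L_\omega|$, and Cauchy–Schwarz finishes the proof. ∎

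### 5.2. The posterior potential

**Lemma 5.2.** *The posterior density of $\mathbf z$ is proportional to $e^{-V}$, with $V$ smooth and even. Outside a $\mathcal G$-measurable event that is exponentially unlikely under $\mathbb P$,*

$$
\|\nabla^2V(\mathbf z)-\nabla^2V(0)\|\le C\|\mathbf z\|^2/N\quad\text{for }\|\mathbf z\|^2\le N, \tag{5.1}
$$

*and*

$$
\Theta\le C\|\Gamma\|_F^2/N . \tag{5.2}
$$

*Proof.* Set $\alpha=\sqrt d/s$ and $\Lambda=\Pi(Y-X')/(s\sqrt N)$. We have $\|\Pi A\|\le2\|A\|$ and $Y-X'=sZ+H$. Thus $\|\Lambda\|\le C$ outside an exponentially unlikely event, which we now exclude.

Write $\mathbf u'=P^\perp\mathbf u$ and $\mathbf g'=Q^\perp\mathbf g$. Since $P^\perp\Lambda Q^\perp=0$,

$$
\begin{aligned}
\log L(H)={}&\alpha\big(\mathbf z_1^*\Lambda\mathbf z_2+\mathbf z_1^*\Lambda\mathbf g'+(\mathbf u')^*\Lambda\mathbf z_2\big)\\
&-\frac{\alpha^2}{2N}\big(\|\mathbf z_1\|^2\|\mathbf z_2\|^2+\|\mathbf z_1\|^2\|\mathbf g'\|^2+\|\mathbf u'\|^2\|\mathbf z_2\|^2\big).
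\end{aligned}
$$

Put $\nu_i=1+\alpha^2\|\mathbf z_i\|^2/N$. Given $\mathbf z$, the vectors $\mathbf u'$ and $\mathbf g'$ are independent Gaussians, with means $\alpha P^\perp\Lambda\mathbf z_2/\nu_2$ and $\alpha Q^\perp\Lambda^*\mathbf z_1/\nu_1$. Integrating them out gives

$$
\begin{aligned}
V(\mathbf z)={}&\frac12\|\mathbf z\|^2-\alpha\mathbf z_1^*\Lambda\mathbf z_2+\frac{\alpha^2}{2N}\|\mathbf z_1\|^2\|\mathbf z_2\|^2\\
&+\frac{\operatorname{tr}P^\perp}2\log\nu_2-\frac{\alpha^2\|P^\perp\Lambda\mathbf z_2\|^2}{2\nu_2}
+\frac{\operatorname{tr}Q^\perp}2\log\nu_1-\frac{\alpha^2\|Q^\perp\Lambda^*\mathbf z_1\|^2}{2\nu_1}.
\end{aligned}
$$

The function $\zeta\mapsto V(\sqrt N\zeta)/N$ is even and is built from quadratic forms of operator norm at most $C$. Its third derivative vanishes at $0$. On the unit ball, its fourth derivative has norm at most $C$ as a multilinear form. This proves (5.1).

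For (5.2), write $\Pi(\mathbf u\mathbf g^*)=\mathbf z_1\mathbf z_2^*+\mathbf u'\mathbf z_2^*+\mathbf z_1(\mathbf g')^*$. The posterior mean of the first term is a block of $\Gamma$. That of the second is

$$
\alpha P^\perp\Lambda\,\mathbb E_{\mathcal G}[\mathbf z_2\mathbf z_2^*/\nu_2],\qquad\text{where}\quad 0\preceq\mathbb E_{\mathcal G}[\mathbf z_2\mathbf z_2^*/\nu_2]\preceq\mathbb E_{\mathcal G}[\mathbf z_2\mathbf z_2^*].
$$

Its Frobenius norm is therefore at most $C\|\Gamma\|_F$. The third term is handled in the same way. ∎

### 5.3. Convexity below the threshold

**Proposition 5.3.** *If $\theta'<1$, then $\|\Gamma\|\le C$ outside an event that is exponentially unlikely under $\mathbb P$.*

*Proof.* Take $\kappa$ from Lemma 4.3, and work on the event of Lemma 5.2. By (5.1), we can choose $\eta\in[1/C,1/4]$ with the following property. For $r_0=\sqrt{\eta N}$, any two values of $\nabla^2V$ on the ball $\mathcal B=\{\|\mathbf z\|\le2r_0\}$ differ in norm by at most $\kappa/4$.

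Since $\Delta/N$ is small, outside a further exponentially unlikely event we have

$$
\mathbb E_{\mathcal G}\,e^{\kappa\min(\|\mathbf z\|^2,N)}\le e^{\kappa r_0^2/32},\qquad \mathbb E_{\mathcal G}\big[\|\mathbf z\|^2\mathbf 1_{\{\mathbf z\notin\mathcal B\}}\big]\le1. \tag{5.3}
$$

The first bound follows from Lemma 4.3 and Markov's inequality. For the second, use also Cauchy–Schwarz, with $\mathbb E\|\mathbf z\|^4\le KN^2$ and $\mathbb P(\mathbf z\notin\mathcal B)\le e^{C\Delta-4\kappa r_0^2}$.

By (5.3), the posterior law $\pi$ of $\mathbf z$ satisfies

$$
\pi(\|\mathbf z\|\le r_0/4)\ge\frac12,\qquad \pi(\|\mathbf z\|\ge3r_0/4)\le e^{-\kappa r_0^2/2}. \tag{5.4}
$$

We claim that $\nabla^2V\succeq(\kappa/4)I$ on $\mathcal B$. Otherwise, there is a unit vector $\mathbf e$ with $\partial_{\mathbf e}^2V\le\kappa/2$ throughout $\mathcal B$. For $\|\mathbf z\|\le r_0/4$, we then have

$$
V(\mathbf z+r_0\mathbf e)+V(\mathbf z-r_0\mathbf e)\le2V(\mathbf z)+\kappa r_0^2/2 .
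$$

The arithmetic–geometric mean inequality gives

$$
e^{-V(\mathbf z+r_0\mathbf e)}+e^{-V(\mathbf z-r_0\mathbf e)}\ge2e^{-\kappa r_0^2/4}e^{-V(\mathbf z)} .
$$

Integrate over $\|\mathbf z\|\le r_0/4$. The two translated balls are disjoint and lie in $\{\|\mathbf z\|\ge3r_0/4\}$. That set therefore has $\pi$-mass at least $e^{-\kappa r_0^2/4}$, contradicting (5.4). The claim follows.

The law $\pi$ conditioned on $\mathcal B$ is even, so it has mean zero. By the Brascamp–Lieb inequality (Appendix A), its covariance is at most $(4/\kappa)I$. Together with the second bound in (5.3), this gives $\|\Gamma\|\le4/\kappa+1$. ∎

## 6. Optimality of the Lanczos iteration

**Theorem 6.1 (Detection).** *Suppose that Assumption 1 holds, and fix $\delta\in(0,\frac12)$.*

(a) *If $\theta<1$, then $\mathrm{TV}(n)\to0$ for every sublinear $n$. In case (G), $\mathrm{TV}(n)\le K\sqrt{n/N}$ for all $n\ge1$.*

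(b) *If $\theta>1$, then $\mathrm{TV}(n)\to0$ for $n\le(\frac12-\delta)n_*$. If also $\mathbb EX_{11}^4<\infty$, then $\mathrm{TV}(n)\to1$ for $n\ge(\frac12+\delta)n_*$.*

*Proof.* (a) Choose $\epsilon$ with $\theta'<1$. The matrix $\Gamma$ has rank at most $n$. By (5.2) and Proposition 5.3, $\Theta\le Cn/N$ outside an exponentially unlikely event. Lemma 5.1, with $\omega=Cn/N$, bounds the total variation distance by $C\sqrt{n/N}$.

In case (G), the standing conditions of Section 3.2 hold when $N$ is large and $n/N$ is below a small constant. In the remaining cases the asserted bound is trivial for large $K$. In case (S), choose $\varpi$ so small that the standing conditions hold and $C\sqrt{n/N}\to0$.

(b) Choose $\epsilon$ so that $(\theta')^n\le N^{1/2-3\delta/4}$. Since $n=\mathrm O(\log N)$, we may arrange that $C\Delta\le N^{\delta/4}$. By (4.5),

$$
\mathbb E\|\Gamma\|_F\le\mathbb E\operatorname{tr}\Gamma=\mathbb E\|\mathbf z\|^2\le N^{1/2-\delta/2}.
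$$

By (5.2), $\Theta\to0$ in $\mathbb P$-probability, uniformly over algorithms. Lemma 5.1 gives $\mathrm{TV}(n)\to0$. The last assertion is Proposition 2.2. ∎

**Theorem 6.2 (Estimation).** *Suppose that Assumption 1 holds, and fix $\delta\in(0,1)$.*

(a) *For every $d>0$ and every sublinear $n$, $\limsup\mathcal O(n)\le\rho(d)$.*

(b) *If $\theta>1$, then $\mathcal O(n)\to0$ for $n\le(1-\delta)n_*$. If also $\mathbb EX_{11}^4<\infty$, then $\mathcal O(n)\to\rho(d)$ for every sublinear $n\ge(1+\delta)n_*$.*

*Proof.* Since $\widehat{\mathbf u}$ lies in the range of $P_k$,

$$
\mathbb E\frac{(\widehat{\mathbf u}^*\mathbf u)^2}{\|\mathbf u\|^2}\le\frac{\mathbb E\|P_k\mathbf u\|^2}N+\mathbb E\Big|1-\frac{\|\mathbf u\|^2}N\Big|\le x_k+\sqrt{2/N}. \tag{6.1}
$$

(a) For sublinear $n$ we may arrange that $C\Delta/N\to0$. Let $\bar x=\max_{t\le k}x_t$ and $\bar y=\max_{t\le k}y_t$. By (4.4),

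$$
\bar x\le f(d'\bar y/c)+o(1),\qquad \bar y\le f(d'\bar x)+o(1).
$$

Every positive limit point $x$ of $\bar x$ thus satisfies $x\le f(d'f(d'x)/c)$, that is,

$$
\frac1x\ge1+\frac c{d'}+\frac c{(d')^2x}.
$$

Hence $x\le\rho(d')$. Apply (6.1) and let $\epsilon\to0$.

(b) For $n\le(1-\delta)n_*$, choose $\epsilon$, and $\varpi$ in case (S), so that $C(\theta')^k\Delta=o(N)$. Then (4.5) and the first inequality in (6.1) give $\mathcal O(n)\to0$. The last assertion follows from (a) and Proposition 2.2. ∎

**Corollary 6.3 (The price of exploiting non-Gaussian noise).** *Assume (G), with non-Gaussian noise.*

(a) *If $1/\mathcal I<\theta<1$, then consistent detection and positive limiting overlap are both achievable with $N$ products. Neither is achievable with $o(N)$ products.*

(b) *If $\theta\ge1$, then an overlap exceeding $\rho(d)$ by a positive constant is achievable with $N$ products, but not with $o(N)$ products.*

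*Proof.* Combine Theorems 6.1(a) and 6.2(a) with Proposition 2.3. In both cases $\rho(d\mathcal I)>\rho(d)$. ∎

We finish with the counting problem of [1]. Consider

$$
Y=X+\sum_{j=1}^r\sqrt{d_j/N}\,\mathbf u_j\mathbf g_j^*,
$$

where the $\mathbf u_j$ and $\mathbf g_j$ are independent standard Gaussian vectors and $d_1\ge\dots\ge d_r>0$ are fixed.

**Corollary 6.4 (Counting spikes).** *Suppose that Assumption 1 holds. Let $\widehat r$ use $n$ products and estimate the number of spikes consistently for both $(d_1,\dots,d_{r-1})$ and $(d_1,\dots,d_r)$. If $d_r<\sqrt c$, then $n$ is not sublinear. If $d_r>\sqrt c$, then*

$$
n\ge(1-o(1))\frac{\log N}{2\log(d_r/\sqrt c)} .
$$

*Proof.* Given access to (1.1) with $d=d_r$, generate the first $r-1$ spikes from the seed and add their contribution to each answer. Then $\widehat r$ gives a consistent test with $n$ products. Apply Theorem 6.1, along subsequences if necessary. ∎

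## Appendix A. Standard identities and inequalities

**Integration by parts.** Let a probability density be proportional to $e^{-\mathcal U}$, let $\xi$ be a smooth vector field with Jacobian $D\xi$, and put $S=\xi\cdot\nabla\mathcal U-\operatorname{div}\xi$. If the terms are integrable and the boundary terms vanish, then

$$
\mathbb E[\phi S]=\mathbb E[\xi\cdot\nabla\phi],\qquad \mathbb ES^2=\mathbb E\big[\nabla^2\mathcal U(\xi,\xi)+\operatorname{tr}\big((D\xi)^2\big)\big]. \tag{A.1}
$$

To obtain the second identity, take $\phi=S$ in the first. Then substitute

$$
\mathbb E[(D\xi\,\xi)\cdot\nabla\mathcal U]=\mathbb E\operatorname{div}(D\xi\,\xi)=\mathbb E\big[\operatorname{tr}\big((D\xi)^2\big)+\xi\cdot\nabla\operatorname{div}\xi\big].
$$

**Entropy inequality.** If $\Psi\ge0$, $\mathbb E\Psi=1$ and $\widetilde{\mathbb E}=\mathbb E[\Psi\,\cdot\,]$, then Jensen's inequality gives

$$
\widetilde{\mathbb E}\phi\le\widetilde{\mathbb E}\log\Psi+\log\mathbb Ee^\phi . \tag{A.2}
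$$

**Brascamp–Lieb inequality** [7]. If $\nabla^2V\succeq\beta I$ on a convex set, with $\beta>0$, then the probability density proportional to $e^{-V}$ on that set has covariance at most $\beta^{-1}I$.

## Appendix B. Proof of Lemma 3.1

**Case (G).** Choose $s<\sigma$ with $(1-s^2)^{-1}<1+\epsilon$, and split off a Gaussian of variance $s^2$. The remainder $x'=X'_{11}$ still has a Gaussian part, so its density $e^{-U}$ is smooth and positive. It has mean zero and variance $1-s^2$.

The mean-zero functions in $C_c^\infty$ are dense among the mean-zero functions in $L^2(e^{-U})$. Approximating $x/(1-s^2)$ and rescaling, we find $h\in C_c^\infty$ with

$$
\mathbb Eh(x')=0,\qquad \mathbb E[x'h(x')]=1,\qquad \mathbb Eh(x')^2<1+\epsilon .
$$

Define

$$
\tau(x)=e^{U(x)}\int_x^\infty h(y)e^{-U(y)}\,\mathrm dy .
$$

Then $\tau\in C_c^\infty$ and $\tau U'-\tau'=h$. In dimension one, (A.1) gives $\mathbb E\tau(x')=\mathbb E[x'h(x')]=1$ and $\mathbb E\chi(x')=\mathbb Eh(x')^2<1+\epsilon$.

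**Case (S).** First construct $\tau$ as above for the density $p$ itself. Following [13], choose an integer $J_0$ with $2\varpi J_0\ge3$, and put

$$
p_s=\sum_{j=0}^{J_0-1}\frac{(-s^2/2)^j}{j!}\,p^{(2j)} .
$$

By (S), $p_s=(1+\mathrm O(s^2))p$ is positive for large $N$, and it integrates to one. Differentiating in $t$ gives

$$
\frac{\mathrm d}{\mathrm dt}\,e^{t\partial^2}\sum_{j<J_0}\frac{(-t)^j}{j!}p^{(2j)}=\frac{(-t)^{J_0-1}}{(J_0-1)!}\,e^{t\partial^2}p^{(2J_0)} .
$$

Integrate up to $t=s^2/2$ and use that the heat semigroup contracts $L^1$. The convolution of $p_s$ with $\mathcal N(0,s^2)$ is then within $Ks^{2J_0}\le KN^{-3}$ of $p$ in $L^1$. Replacing $p$ by this convolution in all $NM$ entries changes the law of $X$ by $\mathrm O(1/N)$.

Finally, take $e^{-U}=p_s$. On the compact support of $\tau$, $U''$ converges uniformly to $(-\log p)''$. Dividing $\tau$ by $\int\tau p_s=1+o(1)$ gives all the required properties for large $N$. ∎
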